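\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Symmetrization for the Willmore energy]{Symmetrization for the Willmore energy\\ and the shape of adhering vesicles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the functional
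\[
J_\lambda[\Phi]:=\int_{\Sp}\Big(H^2+\lambda\,\chi_{\Sp\setminus\cC}\Big)\,dA
\]
on immersed spheres of unit area in $\R^3$, where $\cC$ is the part of the surface in contact with a fixed plane. This is the Seifert--Lipowsky model of vesicle adhesion. Its small slope approximation is the biharmonic Alt--Caffarelli functional of Dipierro, Karakhanyan and Valdinoci.

\medskip

We determine the minimizers for every $\lambda>0$, assuming no symmetry, convexity or embeddedness of the competitors. For $\lambda\le4\pi$ they are round spheres. For $\lambda>4\pi$ the minimizer is unique up to the invariances of the problem, and it is a convex surface of revolution. It is $C^{1,1}$ but not $C^2$, and its free boundary is a circle. We find the asymptotic laws of the contact area at the threshold and at infinity. Symmetry and optimal regularity persist when the enclosed volume is also prescribed, provided that the adhesion is strong enough. We also obtain the optimal Willmore inequality for spheres with a flat part of given area.

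\medskip

The main tool is a rearrangement inequality of P\'olya--Szeg\H o type for the Willmore energy, in which the level sets are those of a component of the Gauss map.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setting of the problem and motivations}

Let $\cA$ be the class of maps $\Phi\in W^{2,2}\cap W^{1,\infty}(\Sp,\R^3)$ which have unit area and satisfy $|d\Phi(X)|\ge c|X|$ almost everywhere, for some $c=c(\Phi)>0$. These are weak immersions in the sense of \cite{Riv}. All $C^{1,1}$ immersions of unit area are included, and self-intersections are allowed. We write $\nu$ for the Gauss map, $H$ for the average of the principal curvatures and $K$ for their product. The Willmore energy and the enclosed volume are
\[
W[\Phi]:=\int_{\Sp}H^2\,dA\qquad\text{and}\qquad V[\Phi]:=\frac13\int_{\Sp}\Phi\cdot\nu\,dA .
\]
The \emph{contact set} of $\Phi$ with the wall $\{x_3=0\}$ is
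\[
\cC:=\{\Phi_3=0\}\cap\{\nu=-e_3\}.
\]
The second condition says that the surface adheres with its outer side. It is automatic for an embedded surface in $\{x_3\ge0\}$ oriented by its outer normal. Given $\lambda>0$, we minimize over $\cA$ the functional
\begin{equation}\label{defJ}
J_\lambda[\Phi]:=\int_{\Sp}\Big(H^2+\lambda\,\chi_{\Sp\setminus\cC}\Big)\,dA .
\end{equation}
The free boundary is the boundary of the contact set. In the \emph{one-phase} problem the wall is impenetrable, that is, one also requires $\Phi_3\ge0$.

Our first motivation comes from the work of Dipierro, Karakhanyan and Valdinoci \cite{DKV} on the functional
\begin{equation}\label{linear}
\int\Big(|\Delta u|^2+\chi_{\{u>0\}}\Big)\,dx .
\end{equation}
In the plane, they propose \eqref{linear} as a linearized model for Willmore surfaces with a flat part. Indeed, on the graph of a function $u\ge0$ with small slope, the integrand in \eqref{defJ} is $\frac14|\Delta u|^2+\lambda\chi_{\{u>0\}}$ to leading order. They ask for the optimal regularity of the minimizers, for the structure of the free boundary, and for the relation between the one-phase and the unconstrained problems. Here we answer the corresponding questions for the geometric problem on closed surfaces, where no linearization is available.

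The second motivation is that \eqref{defJ} is the basic model for the adhesion of a lipid vesicle to a substrate, due to Seifert and Lipowsky \cite{SL}. If the vesicle has area $4\pi R^2$, bending rigidity $\kappa$ and adhesion energy $\mathsf w$ per unit area, then $\lambda=2\pi R^2\mathsf w/\kappa$. By studying surfaces of revolution, Seifert and Lipowsky found that the curvature at the contact line equals $\sqrt{2\mathsf w/\kappa}$. They also found that a vesicle with unconstrained volume binds to the wall through a continuous transition at $\mathsf w=2\kappa/R^2$, which corresponds to $\lambda=4\pi$.

\subsection{Relation with earlier work}

The linearized problem has been studied intensively since \cite{DKV}. M\"uller \cite{M1} proved that planar minimizers of \eqref{linear} with positive Navier data have nonvanishing gradient on their zero set. The variant with $\chi_{\{u\ne0\}}$ was introduced by Grunau and M\"uller \cite{GM}, who proved radial symmetry for radial Navier data. For this variant, Lamboley and Nahon \cite{LN} described the planar free boundary near points of density less than one, and De Philippis, Hirsch and Nahon \cite{DHN} obtained optimal regularity for higher order Bernoulli problems. For the nonlinear bending energy with adhesion, the results that we know concern curves, see Miura \cite{Miu} and M\"uller \cite{M2}. Even there symmetry is delicate, and it is imposed in \cite{M2}.

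In the physics literature, adhering vesicles are usually computed under the assumption of axial symmetry. We refer to \cite{SL,Sei,TFG} for numerical results and formal asymptotics, and to \cite{CG} for the contact condition along a general smooth curve. Without adhesion, minimizing spheres with given area and volume exist by the work of Schygulla \cite{Schy} and of Mondino and Scharrer \cite{MS}, while the axisymmetric class is treated separately in \cite{CV,Met}. To our knowledge, it was not known whether minimizers of \eqref{defJ} are axisymmetric. The usual tools are not available: the equation is of fourth order and has no maximum principle, gluing a surface to its reflection creates an edge of infinite energy, and the Laplacian to which one would apply Talenti's comparison depends on the unknown surface.

Our argument uses several classical ideas. The combination of the isoperimetric and Cauchy--Schwarz inequalities on level sets is that of P\'olya and Szeg\H o \cite{PS} and Talenti \cite{Tal}. Rearrangements of the gradient of a function appear in \cite{GN}. For surfaces which are already axisymmetric, the tangent angle is rearranged in \cite{DHMT} to estimate the total mean curvature. Our symmetrized surface is obtained by averaging a surface area measure, as in Blaschke's symmetrization, and the fact that such operations increase the volume is well known, see \cite{Schn,BBMP}. The new point is that this operation also controls the Willmore energy of an arbitrary immersed sphere.

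\subsection{Main results}

We say that $\Phi$ \emph{parametrizes} a surface $\Sigma$ if $\Phi(\Sp)=\Sigma$ and almost every point of $\Sigma$ has exactly one preimage. The functional $J_\lambda$ is invariant under horizontal translations. It is also invariant under $\Phi\mapsto-\Phi$, which preserves $\nu$ and changes the sign of $V$.

\subsubsection{Classification of the minimizers, and the adhesion transition}

\begin{theorem}\label{thm-main}
The functional $J_\lambda$ attains its minimum in $\cA$ for every $\lambda>0$.
\begin{itemize}
\item[$\bf 1^\circ$] If $\lambda\le4\pi$, then the minimizers are the round spheres.
\item[$\bf 2^\circ$] If $\lambda>4\pi$, then there is a convex surface of revolution $\Sigma_\lambda\subset\{x_3\ge0\}$ such that, for every minimizer $\Phi$, either $\Phi$ or $-\Phi$ parametrizes a horizontal translate of $\Sigma_\lambda$.
\item[$\bf 3^\circ$] The surface $\Sigma_\lambda$ is the union of a disk in the wall and of a cap. The cap is analytic up to its boundary and has $K>0$ in its interior. On its boundary circle,
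\begin{equation}\label{FBC}
H=\sqrt\lambda\qquad\text{and}\qquad K=0 .
\end{equation}
The whole surface is of class $C^{1,1}$ and not of class $C^2$.
\end{itemize}
\end{theorem}

Since these surfaces can be placed in $\{x_3\ge0\}$, Theorem~\ref{thm-main} also solves the one-phase problem. The profile of $\Sigma_\lambda$ is given by the ordinary differential system \eqref{ODE}. Let $\theta_\lambda$ be the area of its contact disk and $v_\lambda$ the volume that it encloses.

\begin{theorem}\label{thm-area}
The map $\lambda\mapsto\theta_\lambda$ is an increasing analytic diffeomorphism from $(4\pi,+\infty)$ onto $(0,\frac12)$. Moreover,
\begin{equation}\label{laws}
\theta_\lambda\sim\frac{\lambda-4\pi}{16\pi\,|\log(\lambda-4\pi)|}\quad\text{as }\lambda\searrow4\pi,
\qquad\qquad
\frac12-\theta_\lambda\sim\sqrt{\frac{2\pi}{\lambda}}\quad\text{as }\lambda\to+\infty,
\end{equation}
and $v_\lambda\to0$ as $\lambda\to+\infty$.
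\end{theorem}

\subsubsection{Prescribed volume}

Let $v_*:=1/(6\sqrt\pi)$ be the volume enclosed by the round sphere of unit area.

\begin{theorem}\label{thm-vol}
Let $\lambda>4\pi$ and $v\in[v_\lambda,v_*)$. Then $J_\lambda$ attains its minimum in $\{\Phi\in\cA: V[\Phi]=v\}$. Every minimizer parametrizes a convex surface of revolution in $\{x_3\ge0\}$ which has the properties listed in $\bf 3^\circ$ of Theorem~\ref{thm-main}.
\end{theorem}

By Theorem~\ref{thm-area}, this applies to every $v\in(0,v_*)$ as soon as $\lambda$ is large enough.

\subsubsection{The optimal Willmore inequality for spheres with a flat part}

Define $W_*:[0,\frac12)\to\R$ by $W_*(0):=4\pi$ and $W_*(\theta_\lambda):=W[\Sigma_\lambda]$.

\begin{theorem}\label{thm-ineq}
Let $\Phi\in\cA$, let $e\in\Sp$ and suppose that the set $\{\nu=e\}$ has area $\theta>0$. Then $\theta<\frac12$ and
\[
W[\Phi]\ge W_*(\theta)>4\pi(1+\theta).
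\]
If $W[\Phi]=W_*(\theta)$, then $\Phi$ parametrizes a surface congruent to $\Sigma_\lambda$, where $\theta_\lambda=\theta$. The function $W_*$ is strictly convex, $W_*'(\theta_\lambda)=\lambda$, and $W_*(\theta)\sim4\pi/(1-2\theta)$ as $\theta\to\frac12$.
\end{theorem}

For convex surfaces, Minkowski's inequality $\int H\,dA\ge\sqrt{4\pi}$ gives $W\ge4\pi/(1-\theta)$. This detects the threshold $4\pi$ in the convex class, but it stays bounded as $\theta\to\frac12$.

\subsubsection{The symmetrization principle}

Let $\cM$ be the set of probability measures on $[-1,1]$ with mean zero. Given $\mu\in\cM$, we denote by $f$ the density of its absolutely continuous part, and for $t\in(-1,1)$ we set
\begin{equation}\label{notation}
N(t):=1-t^2,\qquad a(t):=-\int_{[-1,t]}s\,d\mu(s)\ge0,\qquad \rho(t):=\frac{N(t)f(t)}{2a(t)},
\end{equation}
with $\rho:=1$ where $a=0$. The \emph{reduced Willmore energy} of $\mu$ is
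\begin{equation}\label{defR}
\cR(\mu):=4\pi+\frac\pi2\int_{-1}^1\Gamma(\rho(t))\,dt,\qquad\text{where}\quad\Gamma(\rho):=\frac{(1-\rho)_+^2}{\rho}\in[0,+\infty].
\end{equation}

These quantities have a geometric meaning. Let $\hat\mu$ be the measure on $\Sp$ which is invariant under rotations about the vertical axis and whose image under $x\mapsto-x_3$ is $\mu$. It has barycenter zero. It is concentrated on a great circle only if $\mu=\delta_0$ or $\mu=\frac12(\delta_{-1}+\delta_1)$. We call these two measures \emph{degenerate}, and for them we set $V(\mu):=0$. In all other cases, Minkowski's theorem \cite[Section 8.2]{Schn} gives a convex body $\Omega_\mu$ with surface area measure $\hat\mu$. It is unique up to translations, and hence it is a body of revolution. We place its axis on the $x_3$-axis and its lowest point at height zero, and we set $\Sigma_\mu:=\partial\Omega_\mu$ and $V(\mu):=|\Omega_\mu|$.

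Thus $t=-1$ corresponds to the top of $\Sigma_\mu$ and $t=1$ to its contact with the wall. If $t$ is not an atom of $\mu$, the divergence theorem shows that the parallel on which $-\nu_3=t$ has radius $r(t)=\sqrt{a(t)/\pi}$. On an interval where $\mu$ has a positive continuous density, the curvature $\kappa_1$ of the meridian and the other principal curvature $\kappa_2$ satisfy
\begin{equation}\label{curv}
\kappa_1\kappa_2=\frac{2\pi}f,\qquad\kappa_2=\frac{\sqrt N}r,\qquad\frac{\kappa_2}{\kappa_1}=\rho .
\end{equation}

\begin{definition}\label{def-reg}
We say that $\mu\in\cM$ is regular if $\mu=f\,dt+\theta\delta_1$, where $\theta>0$ and $f$ is smooth and positive in $(-1,1)$, if $\rho\le1$, and if $\kappa_1$ is bounded above and below by positive constants.
\end{definition}

If $\mu$ is regular, then $\Sigma_\mu$ is a $C^{1,1}$ surface of unit area with a contact disk of area $\theta$. Since $H^2=K+\frac14(\kappa_1-\kappa_2)^2$, formula \eqref{curv} gives
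\begin{equation}\label{attained}
W[\Sigma_\mu]=\cR(\mu)\qquad\text{for every regular }\mu .
\end{equation}

\begin{theorem}\label{thm-sym}
Let $\Phi\in\cA$, and let $\mu_\Phi$ be the image of the area measure $dA$ under $-\nu_3$. Then $\mu_\Phi\in\cM$ and
\begin{equation}\label{sym}
W[\Phi]\ge\cR(\mu_\Phi),\qquad\qquad|V[\Phi]|\le V(\mu_\Phi).
\end{equation}
If $\mu_\Phi$ is regular and $W[\Phi]=\cR(\mu_\Phi)$, then $\Phi$ or $-\Phi$ parametrizes a translate of $\Sigma_{\mu_\Phi}$.
\end{theorem}

Because of the positive part in \eqref{defR}, the number $\cR(\mu)$ can be smaller than the Willmore energy of $\Sigma_\mu$, which may even have conical points. So Theorem~\ref{thm-sym} does not by itself reduce \eqref{defJ} to surfaces of revolution. We shall prove that the minimizers of the reduced problem with positive contact area are regular, so that nothing is lost.

Our results concern global minimizers of spherical type. We make no claim about volumes $v<v_\lambda$, or about uniqueness in Theorem~\ref{thm-vol}. For higher genus we only have the observation in Remark~\ref{rem-genus}.

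\subsection{Plan of the paper}

Theorem~\ref{thm-sym} is proved in Section~\ref{sec-sym}. Section~\ref{sec-ex} gives the existence of minimizers for the reduced problem, and Section~\ref{sec-var} gives their regularity and the free boundary condition. In Section~\ref{sec-mono} we prove a monotonicity property of the profiles, which yields uniqueness. Theorems~\ref{thm-main}--\ref{thm-ineq} are deduced in Section~\ref{sec-proofs}. An appendix deals with the differential equation at the top of the surface.

\section{Symmetrization of the Gauss map, and proof of Theorem~\ref{thm-sym}}\label{sec-sym}

\subsection{Known facts}

The Gauss--Bonnet formula $\int K\,dA=4\pi$ holds for all $\Phi\in\cA$, see \cite{KL,Riv}. The form $K\,dA$ is the pull-back under $\nu$ of the area form of $\Sp$, and smooth maps are dense in $W^{1,2}(\Sp,\Sp)$, see \cite{SU}. Hence $\nu$ has degree one, and
\begin{equation}\label{degree}
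\text{the image of $K\,dA$ under $\nu$ is the area measure of $\Sp$.}
\end{equation}

For a nondegenerate $\mu\in\cM$, let $h_\mu(t)$ be the support function of $\Omega_\mu$ at a unit vector with third component $-t$. Then $h_\mu(1)=0$, and
\begin{equation}\label{support}
h_\mu(t)\ge r\sqrt{N(t)}-zt
\end{equation}
for every point of $\Sigma_\mu$ at distance $r$ from the axis and height $z$. Equality holds exactly when this point has an outer normal with $-\nu_3=t$. Minkowski's first inequality \cite[Section 7.2]{Schn} reads
\begin{equation}\label{mink}
\int h_\mu\,d\mu'\ge3V(\mu)^{1/3}V(\mu')^{2/3},\qquad\text{with equality for }\mu'=\mu .
\end{equation}
We also use the continuity of the solution of Minkowski's problem:
\begin{equation}\label{cont}
\begin{split}
&\text{if $\mu_j\rightharpoonup\mu$ in $\cM$, and either $\mu$ is nondegenerate or $\inf_jV(\mu_j)>0$,}\\
&\text{then $\mu$ is nondegenerate, $h_{\mu_j}\to h_\mu$ uniformly and $V(\mu_j)\to V(\mu)$.}
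\end{split}
\end{equation}
In both cases the bodies $\Omega_{\mu_j}$ have bounded diameters, and \eqref{cont} follows from Blaschke's selection theorem, the weak continuity of surface area measures and uniqueness, as in \cite[Section 8.2]{Schn}.

\subsection{The inequality for the energy}

Fix $\Phi\in\cA$, and write $T:=-\nu_3\in W^{1,2}(\Sp)$ and $\mu:=\mu_\Phi$. Since $\nu_3\,dA=d\Phi_1\wedge d\Phi_2$, Stokes' theorem shows that $\mu$ has mean zero. By \eqref{degree}, it gives positive mass to every subinterval of $(-1,1)$, so it is nondegenerate.

For $G\in L^1(dA)$ we set
\[
[G](t):=\lim_{\e\searrow0}\frac1\e\int_{\{t<T<t+\e\}}G\,dA .
\]
The limit exists for almost every $t\in(-1,1)$, and it is the density of the absolutely continuous part of the image of $G\,dA$ under $T$. In particular $[1]=f$, and $[K]=2\pi$ by \eqref{degree}.

On the set $M:=\{|T|<1\}$ we use an orthonormal tangent frame whose first vector is the normalized tangential part of $e_3$. Let $(L_{ij})$ be the symmetric matrix of the shape operator $d\nu\circ(d\Phi)^{-1}$ in this frame. Gradients and norms are taken in the induced metric. The tangential part of $e_3$ has length $\sqrt{1-T^2}$, and its image under the shape operator is $-\nabla T$. Therefore
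\[
\xi:=\frac{|\nabla T|}{\sqrt{1-T^2}}=\sqrt{L_{11}^2+L_{12}^2}\qquad\text{in }M .
\]
Since $K=L_{11}L_{22}-L_{12}^2$, we obtain the pointwise relation
\begin{equation}\label{key}
\xi^2+K=2HL_{11}\le2|H|\,\xi .
\end{equation}
Let $m:=[\xi^2]$. By \eqref{key} and the Cauchy--Schwarz inequality, $m+2\pi\le2\sqrt{[H^2]\,m}$. Hence $m>0$ and
\begin{equation}\label{level1}
[H^2]\ge\frac{(m+2\pi)^2}{4m}=2\pi+\frac{(m-2\pi)^2}{4m}\qquad\text{a.e. in }(-1,1).
\end{equation}
A lower bound for $m$ comes from the isoperimetric inequality in the horizontal plane.

\begin{lemma}\label{lem-iso}
Almost everywhere in $(-1,1)$ we have
\begin{equation}\label{level2}
4\pi a\le N\,[\xi]^2\le Nmf .
\end{equation}
\end{lemma}

\begin{proof}
The second inequality is the Cauchy--Schwarz inequality. For the first, let $\Phi':=(\Phi_1,\Phi_2)$, and for $y\in\R^2$ let $n_t(y)$ be the sum of the signs of $\nu_3$ over the points of $\{T\le t\}$ at which $\Phi'=y$. By the area formula, $n_t$ is an integer valued integrable function with bounded support, and
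\[
\int_{\R^2}\varphi\,n_t\,dy=\int_{\{T\le t\}}\varphi(\Phi')\,\nu_3\,dA
\]
for every continuous $\varphi$. In particular $\int n_t=a(t)$.

Take $X\in C_0^\infty(\R^2,\R^2)$ with $|X|\le1$. The form $\omega:=X_1(\Phi')\,d\Phi_2-X_2(\Phi')\,d\Phi_1$ satisfies $|\omega|\le1$ and $d\omega=(\operatorname{div}X)(\Phi')\,\nu_3\,dA$. Let $\chi_\e$ be equal to $1$ in $(-\infty,t]$, equal to $0$ in $[t+\e,+\infty)$ and affine in between. By Stokes' theorem,
\[
\Big|\int_{\Sp}\chi_\e(T)\,d\omega\Big|\le\frac1\e\int_{\{t<T<t+\e\}}|\nabla T|\,dA .
\]
Letting $\e\to0$, we see that for almost every $t$ the function $n_t$ has bounded variation, with $|Dn_t|(\R^2)\le\sqrt{N(t)}\,[\xi](t)$. Since $n_t$ is integer valued, the sharp Sobolev inequality in $BV(\R^2)$ gives
\[
4\pi a(t)\le4\pi\int_{\R^2}n_t^2\le\big(|Dn_t|(\R^2)\big)^2\le N(t)\,[\xi](t)^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{sym}]
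By \eqref{level2} we have $m\ge2\pi/\rho$ where $a>0$. The last term in \eqref{level1} is nonnegative, and it is strictly increasing for $m\ge2\pi$. Hence $[H^2]\ge2\pi+\frac\pi2\Gamma(\rho)$ almost everywhere, and
\[
W[\Phi]\ge\int_{-1}^1[H^2]\,dt\ge\cR(\mu).
\]

We turn to the volume. Let $u$ be the winding number of $\Phi$. It is an integer valued function in $BV(\R^3)$ with bounded support, $-Du$ is the image of $\nu\,dA$ under $\Phi$, and $\int u=V[\Phi]$. Let $\mathsf h$ be the support function of $\Omega_\mu$ on $\R^3$. Wulff's inequality states that
\[
\int_{\partial^*E}\mathsf h(\pm\nu_E)\,d\mathcal H^2\ge3V(\mu)^{1/3}|E|^{2/3}
\]
for every bounded set $E$ of finite perimeter and for either sign. We apply it to the sets $\{\pm u\ge j\}$, with $j=1,2,\dots$, whose measures add up to $\int|u|$. Using the coarea formula, the subadditivity of $s\mapsto s^{2/3}$ and the sublinearity of $\mathsf h$, we get
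\[
3V(\mu)^{1/3}\Big(\int|u|\Big)^{2/3}\le\int_{\R^3}\mathsf h(-Du)\le\int_{\Sp}\mathsf h(\nu)\,dA=\int h_\mu\,d\mu=3V(\mu).
\]
This proves that $|V[\Phi]|\le V(\mu)$.
\end{proof}

\subsection{The equality case}

\begin{proof}[End of the proof of Theorem~\ref{thm-sym}]
Suppose that $\mu$ is regular and $W[\Phi]=\cR(\mu)$. Let $\kappa_1(t)$, $\kappa_2(t)$ and $H_*(t)$ be the principal curvatures and the mean curvature of $\Sigma_\mu$. Since $\rho\le1$, equality must hold in \eqref{level1} and \eqref{level2} almost everywhere. By \eqref{curv} and \eqref{key}, this means that
\[
[\xi]=\kappa_1f,\qquad[\xi^2]=\kappa_1^2f,\qquad[H^2]=H_*^2f,\qquad[HL_{11}]=H_*\kappa_1f .
\]
Expanding the squares, we find
\[
\big[(\xi-\kappa_1(T))^2\big]=0\qquad\text{and}\qquad\big[(\kappa_1(T)H-H_*(T)L_{11})^2+H_*(T)^2L_{12}^2\big]=0 .
\]
Since $\mu$ is absolutely continuous in $(-1,1)$, we have $\int_MG\,dA=\int[G]\,dt$ for all integrable $G$. So both expressions in brackets vanish almost everywhere in $M$. Consequently there is a measurable function $\sigma:M\to\{\pm1\}$ such that
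\[
(L_{ij})=\sigma\operatorname{diag}\big(\kappa_1(T),\kappa_2(T)\big)\qquad\text{a.e. in }M .
\]
Let $X$ be the inverse of the Gauss map of $\Sigma_\mu$. It is a smooth immersion of $\Sp_*:=\Sp\setminus\{\pm e_3\}$, and we have shown that
\begin{equation}\label{dPhi}
K>0\qquad\text{and}\qquad d\Phi=\sigma\,\nu^*(dX)\qquad\text{a.e. in }M .
\end{equation}

We now prove that $\sigma$ is constant. Up to a null set, $M$ is a countable union of sets on which $\nu$ is Lipschitz. The area formula, \eqref{degree} and the positivity of $K$ show that $\nu$ has multiplicity one almost everywhere. Thus $\nu:M\to\Sp_*$ is a bijection up to null sets, and it carries $K\,dA$ to the area measure. Set $Y:=\Phi\circ\nu^{-1}$ and $\tilde\sigma:=\sigma\circ\nu^{-1}$. For every smooth $1$-form $\omega$ with compact support in $\Sp_*$ and for $j=1,2,3$, Stokes' theorem and \eqref{dPhi} give
\[
0=\int_{\Sp}d\big(\Phi_j\,\nu^*\omega\big)=\int_{\Sp_*}\big(\tilde\sigma\,dX_j\wedge\omega+Y_j\,d\omega\big).
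\]
That is, $dY=\tilde\sigma\,dX$ in the sense of distributions. Differentiating, we get $d\tilde\sigma\wedge dX_j=0$ for all $j$. As $X$ is an immersion, $\tilde\sigma$ is constant. After replacing $\Phi$ by $-\Phi$ if necessary, and after a translation, we conclude that $\Phi=X\circ\nu$ almost everywhere in $M$.

It remains to identify the set $\{T=1\}$. The function $X_3$ extends to a Lipschitz function on $\Sp$, because $\kappa_1$ is bounded below. The function $\Phi_3-X_3\circ\nu\in W^{1,2}(\Sp)$ vanishes in $M$. Outside $M$, both $d\Phi_3$ and $d(X_3\circ\nu)$ vanish almost everywhere. Hence this function is zero, and $\Phi_3=0$ almost everywhere in $\{T=1\}$.

Finally, by Stokes' theorem the signed multiplicity of $\Phi'$ on the whole of $\Sp$ is zero almost everywhere. The set $M$ contributes to it the characteristic function of the contact disk of $\Sigma_\mu$, and each point of $\{T=1\}$ contributes $-1$. So, up to null sets, $\Phi$ maps $\{T=1\}$ bijectively onto this disk. By continuity $\Phi(\Sp)=\Sigma_\mu$, and the proof is complete.
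\end{proof}

\begin{remark}\label{rem-round}
{\rm We shall also need the classical fact that $W[\Phi]=4\pi$ only for round spheres. In our class it can be seen as follows. Since $H^2\ge K$, equality gives $d\nu=H\,d\Phi$, and hence $\int H\,d\varphi\wedge d\Phi_j=0$ for all $\varphi\in W^{1,2}$. Every smooth $1$-form $\omega$ can be written as $\sum_j\varphi_j\,d\Phi_j$ with $\varphi_j\in W^{1,2}\cap L^\infty$, so $\int H\,d\omega=0$. Therefore $H$ and $\nu-H\Phi$ are constant, and the round sphere is covered once by \eqref{degree}.}
\end{remark}

\section{Existence of minimizers for the reduced problem}\label{sec-ex}

For $\lambda>0$ and $v\in[0,v_*)$ we define
\[
E_\lambda(\mu):=\cR(\mu)+\lambda\big(1-\mu(\{1\})\big)\qquad\text{and}\qquad\cM_v:=\{\mu\in\cM: V(\mu)\ge v\}.
\]
The contact set of $\Phi$ is contained in $\{\nu=-e_3\}$. Hence Theorem~\ref{thm-sym} gives
\begin{equation}\label{lower}
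J_\lambda[\Phi]\ge W[\Phi]+\lambda\big(1-\mu_\Phi(\{1\})\big)\ge E_\lambda(\mu_\Phi)\qquad\text{for all }\Phi\in\cA .
\end{equation}

\begin{lemma}\label{lem-ex}
The functional $E_\lambda$ attains a finite minimum in $\cM_v$.
\end{lemma}

\begin{proof}
The measure $dt/2$, which corresponds to the round sphere, belongs to $\cM_v$ and has energy $4\pi+\lambda$. The set $\cM_v$ is weakly compact by \eqref{cont}, and $\mu\mapsto\mu(\{1\})$ is upper semicontinuous. So it suffices to show that $\cR$ is lower semicontinuous.

Let $\mu_j\rightharpoonup\mu$, and let $a_j$, $\rho_j$ be the corresponding functions in \eqref{notation}. Let $I$ be a compact interval in the interior of $\{a>0\}$ whose endpoints are not atoms of $\mu$. The functions $a_j$ and $a$ are nondecreasing for $t\le0$ and nonincreasing for $t\ge0$. Their minima over $I$ are therefore attained at the endpoints, and $\min_Ia_j\to\min_Ia$. Since $\Gamma$ is convex and nonincreasing, Jensen's inequality gives
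\[
\liminf_{j\to\infty}\int_I\Gamma(\rho_j)\,dt\ge\liminf_{j\to\infty}|I|\,\Gamma\left(\frac{\mu_j(I)\max_IN}{2|I|\min_Ia_j}\right)=|I|\,\Gamma\left(\frac{\mu(I)\max_IN}{2|I|\min_Ia}\right).
\]
We sum over partitions which exhaust the interior of $\{a>0\}$ and whose mesh tends to zero. By Lebesgue's differentiation theorem, the argument of $\Gamma$ on the right converges to $\rho$ almost everywhere. The claim follows from Fatou's lemma.
\end{proof}

\section{First variation, regularity and the free boundary condition}\label{sec-var}

In addition to \eqref{notation}, we use the functions
\[
S(t):=\mu([-1,t])\qquad\text{and}\qquad g(t):=\int(t-s)_+\,d\mu(s)=a(t)+tS(t).
\]
They satisfy $g'=S$ and $g''=\mu$ in $(-1,1)$, and $g(1)=1$.

\begin{prop}\label{prop-reg}
Let $\mu$ minimize $E_\lambda$ in $\cM_v$, and suppose that $\theta:=\mu(\{1\})>0$. Then $\mu$ is regular, $\Sigma_\mu$ has the properties in $\bf 3^\circ$ of Theorem~\ref{thm-main}, and $a/N$ has a finite positive limit at $t=-1$. If in addition $V(\mu)>v$, then
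\begin{equation}\label{nopressure}
\rho=\Big(1+\frac DN\Big)^{-1/2},\qquad\text{with}\quad D=\frac{4\lambda\theta}\pi\,g .
\end{equation}
\end{prop}

In the rest of this section, $\mu$ is as in Proposition~\ref{prop-reg} and $h:=h_\mu$. Let $t_0\in[-1,0)$ be the smallest point of the support of $\mu$. Then $a>0$ in $(t_0,1)$, and $a\ge\theta$ in $[0,1)$. Since $\cR(\mu)$ is finite, $f>0$ almost everywhere in $(t_0,1)$, so $\mu$ is nondegenerate. The function
\[
\gamma:=-\frac\pi2\,\rho\,\Gamma'(\rho)=\frac\pi2\,\frac{(1-\rho^2)_+}{\rho}\le\frac\pi2\big(\Gamma(\rho)+2\big)
\]
is integrable and vanishes in $(-1,t_0)$. We set $B(t):=\int_t^1\gamma/a$, the integrand being zero where $a=0$.

\begin{lemma}\label{lem-EL}
There exists $P\ge0$, with $P=0$ if $V(\mu)>v$, such that the following holds. Let
\begin{equation}\label{defF}
\alpha:=\lambda\theta+\frac32PV(\mu)>0\qquad\text{and}\qquad F(t):=\alpha(1-t)+\lambda t-tB(t)-\frac P2h(t).
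\end{equation}
\begin{itemize}
\item[(i)] Almost everywhere in $(t_0,1)$ we have $F=\gamma/f=\frac{\pi N}{4a}(\rho^{-2}-1)_+$.
\item[(ii)] The singular part of $\mu$ in $[t_0,1)$ is concentrated on $\{F=0\}$.
\item[(iii)] If $t_0>-1$ and $t_0$ is an atom of $\mu$, then $\int_{-1}^{t_0}F\,dt\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\eta:=\varphi\mu$, where $\varphi$ is a bounded Borel function with compact support in $(t_0,1)$, or in $[t_0,1)$ if $t_0$ is an atom. For small $|\e|$, the measure
\[
\mu_\e:=\frac{\mu+\e\eta-\e\left(\int t\,d\eta\right)\delta_1}{1+\e\int(1-t)\,d\eta}
\]
belongs to $\cM$, because $\theta>0$. In this proof a dot denotes the derivative at $\e=0$. First,
\[
\dot\theta=-\int\big(t+\theta(1-t)\big)\,d\eta .
\]
Next, in $(t_0,1)$ we have $\rho_\e=\rho\,(1+\e\varphi)/(1+\e\tilde\varphi)$, where $\tilde\varphi(t):=-a(t)^{-1}\int_{[-1,t]}s\,d\eta(s)$ is bounded. By dominated convergence and Fubini's theorem,
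\[
\dot\cR=-\int_{t_0}^1\gamma\,(\varphi-\tilde\varphi)\,dt=-\int_{t_0}^1\gamma\varphi\,dt-\int tB\,d\eta .
\]
Finally, write $V:=V(\mu)$ and $V_\e:=V(\mu_\e)$. Applying \eqref{mink} twice, we get
\[
V_\e^{-1/3}\int h_{\mu_\e}\,d(\mu_\e-\mu)\le3\big(V_\e^{2/3}-V^{2/3}\big)\le V^{-1/3}\int h\,d(\mu_\e-\mu).
\]
Together with \eqref{cont} and $h(1)=0$, this yields
\[
\dot V=\frac12\int\big(h-3V(1-t)\big)\,d\eta .
\]
This linear functional of $\eta$ is not zero, since \eqref{support} gives $h\ge\sqrt{\theta N/\pi}>3V(1-t)$ for $t<1$ close to $1$.

By minimality, $\dot V>0$ implies $\dot E_\lambda\ge0$. Hence $\dot E_\lambda=P\dot V$ for some $P\ge0$, and $P=0$ if the constraint is inactive. Now
\begin{equation}\label{firstvar}
\dot E_\lambda-P\dot V=\int F\,d\eta-\int_{t_0}^1\gamma\varphi\,dt .
\end{equation}
So $F\mu=\gamma\,dt$ in $[t_0,1)$, which gives (i) and (ii).

In the situation of (iii), add to $\eta$ the Lebesgue measure on $(-1,t_0)$, and take $\e>0$. Geometrically, we round off a conical tip by a small spherical cap. Then $\rho_\e=1$ in $(-1,t_0)$, so this interval contributes nothing to the integral in \eqref{defR}, and the formulas above remain valid. The right hand side of \eqref{firstvar} now equals $\int_{-1}^{t_0}F\,dt$. We can choose $\varphi$ so that $\dot V$ is any prescribed positive number, and then $\dot E_\lambda\ge0$. Letting this number tend to zero, we obtain (iii).
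\end{proof}

\begin{lemma}\label{lem-ac}
We have $t_0=-1$ and $\mu=f\,dt+\theta\delta_1$. The density $f$ is continuous and positive in $(-1,1)$, and
\begin{equation}\label{rhoD}
\rho=\Big(1+\frac DN\Big)^{-1/2}\le1,\qquad\text{where}\quad D:=\frac4\pi\,aF\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
The function $F$ is continuous in $(t_0,1]$, and it is nonnegative by (i). Since $\rho<1$ almost everywhere in $\{F>0\}$,
\begin{equation}\label{Bprime}
0\le-B'=\frac{Ff}a=\frac{2F\rho}N\le\frac{2F}N .
\end{equation}
In particular $B$ and $F$ are locally Lipschitz in $(t_0,1)$.

\medskip
\noindent\emph{Step 1: the zeros of $F$.}
Let $Z:=\{t\in(t_0,1):F(t)=0\}$ and $t_1\in Z$. By \eqref{Bprime}, we have $B(t)-B(t_1)=O(|t-t_1|^2)$. Let $(r,z)$ be any point of the meridian for which equality holds in \eqref{support} at $t_1$, and set
\[
\widetilde F(t):=\alpha+t\Big(\lambda-\alpha-B(t_1)+\frac P2z\Big)-\frac P2r\sqrt{N(t)} .
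\]
Since $P\ge0$ and $F\ge0$, we have $\widetilde F(t)\ge-C|t-t_1|^2$ near $t_1$, while $\widetilde F(t_1)=0$. Hence $\widetilde F'(t_1)=0$, and
\[
0=\widetilde F(t_1)-t_1\widetilde F'(t_1)=\alpha-\frac{Pr}{2\sqrt{N(t_1)}} .
\]
Thus $P>0$ and $r=\ell\sqrt{N(t_1)}$, where $\ell:=2\alpha/P$. The equation $\widetilde F'(t_1)=0$ then determines $z$. So the point $(r,z)$ is unique, $t_1$ is not an atom of $\mu$, and $a(t_1)=\pi\ell^2N(t_1)$.

If $Z$ is not empty, the $BV$ function $a-\pi\ell^2N$ is therefore continuous and zero at every point of $Z$. The diffuse part of the derivative of a $BV$ function vanishes on each of its level sets \cite[Proposition 3.92]{AFP}. Hence the measure $-t\mu+2\pi\ell^2t\,dt$ vanishes on $Z$. As $Z$ contains no atoms, $\mu=2\pi\ell^2\,dt$ on $Z$, and so $\rho=1$ almost everywhere in $Z$.

Together with (i) and (ii), this shows that $\mu$ is absolutely continuous in $(t_0,1)$ and that \eqref{rhoD} holds there. So $a$ is continuous in $(t_0,1)$, the functions $\rho$ and $f$ have positive continuous representatives, and
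\begin{equation}\label{loga}
(\log a)'=-\frac{2t\rho}N\qquad\text{in }(t_0,1).
\end{equation}

\medskip
\noindent\emph{Step 2: there is no conical tip.}
Suppose that $t_0>-1$. By \eqref{loga}, the function $a$ has a positive limit as $t\searrow t_0$. So $t_0$ is an atom, and $F(t_0)=0$ by (ii). For $t<t_0$ we have $a(t)=0$. Hence, in $[-1,t_0]$, the function $B$ is constant and $h(t)=-z_0t$, where $z_0$ is the height of $\Omega_\mu$. Then \eqref{defF} gives $F(t)=\alpha(1-t/t_0)<0$ in $[-1,t_0)$, which contradicts (iii).

\medskip
\noindent\emph{Step 3: there is no flat top.}
Suppose that $-1$ is an atom. Then $B(-1)$ is finite and $F(-1)=0$. For $t<0$ we have $-tB(t)\le B(-1)$ and $h(t)\ge-z_0t$, while $h(-1)=z_0$. Thus $F(t)\le C(1+t)$. By \eqref{rhoD}, the function $\rho$ is bounded away from zero near $-1$, and so is $a$. Then $f=2a\rho/N$ is not integrable, a contradiction.
\end{proof}

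\begin{proof}[Proof of Proposition~\ref{prop-reg}]
By Lemma~\ref{lem-ac}, the meridian is a $C^1$ curve $(r(t),z(t))$, with
\[
a=\pi r^2,\qquad a'=-tf,\qquad z'=-\frac{\sqrt N\,f}{2\pi r},\qquad h=r\sqrt N-zt .
\]
The volume of the part of $\Omega_\mu$ above the height $z(t)$ is $\cV(t):=\frac12\int_{-1}^tr\sqrt Nf$. Let $Q:=\lambda-\alpha-B+\frac P2z$, so that $F=\alpha+tQ-\frac P2r\sqrt N$. By \eqref{Bprime},
\[
(aQ)'=-tfQ+Ff+\frac P2az'=\Big(\alpha-\frac34Pr\sqrt N\Big)f .
\]
For $t$ close to $-1$ we have $a(t)\le a(s)$ for all $s\in(t,1)$, and $a(t)\to0$ as $t\to-1$. So $aB\to0$ by dominated convergence, and hence $aQ\to0$. Integrating, we find $aQ=\alpha S-\frac32P\cV$, that is,
\begin{equation}\label{first}
\frac\pi4D=\alpha g-\frac P2U,\qquad\text{where}\quad U:=ar\sqrt N+3t\cV .
\end{equation}
If $V(\mu)>v$, then $P=0$ and $\alpha=\lambda\theta$, and this is \eqref{nopressure}.

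We now look at the top of the surface. For $t<0$, the part of $\Omega_\mu$ above the height $z(t)$ lies in the cone tangent to $\Sigma_\mu$ along the corresponding parallel. This cone has volume $ar\sqrt N/(3|t|)$, so $U\ge0$. By \eqref{rhoD} and \eqref{first},
\[
0\le1-\rho\le\frac DN\le\frac{Cg}{1+t}\le CS\qquad\text{in }(-1,0).
\]
In particular $\rho\to1$ as $t\to-1$. Then \eqref{loga} gives $(\log a)'\ge\frac1{2(1+t)}$ near $-1$, and so $S\le2a\le C\sqrt{1+t}$ there. The function $q:=a/N$ satisfies
\begin{equation}\label{logq}
(\log q)'=\frac{2t(1-\rho)}N,
\end{equation}
and the right hand side is integrable near $-1$. Hence $q$ has a finite positive limit at $-1$.

Differentiating $U$, we find $U'=3\cV-tar/\sqrt N$ and $U''=\pi^{-1/2}q^{3/2}(3\rho-1)$. Therefore $D$ and $D'$ vanish at $-1$, and
\[
D''=\frac{8\alpha}\pi\,q\rho-\frac{2P}{\pi^{3/2}}\,q^{3/2}(3\rho-1).
\]
By Lemma~\ref{lem-pole}, the functions $q$ and $\rho$ are analytic at $t=-1$. So are $r^2=qN/\pi$, whose derivative at $-1$ is positive, and $z'=-\rho\sqrt{q/\pi}$. Thus $z$ is an analytic function of $r^2$, and $\Sigma_\mu$ is analytic near its top, where $\kappa_1=\kappa_2=\sqrt{\pi/q}>0$.

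At the other end we have $F(1)=\lambda$ and $a\to\theta$, so $D\to4\lambda\theta/\pi$. By \eqref{curv} and \eqref{rhoD},
\begin{equation}\label{kappa}
\kappa_1=\frac{\sqrt{N+D}}r\to2\sqrt\lambda\qquad\text{and}\qquad\kappa_2=\frac{\sqrt N}r\to0\qquad\text{as }t\to1 .
\end{equation}
This is the free boundary condition \eqref{FBC}. It also shows that $\kappa_1$ extends to a positive continuous function on $[-1,1]$. In the variable $\psi$ defined by $t=-\cos\psi$, we have
\[
\frac d{d\psi}(r,z,S,\cV)=\frac1{\kappa_1}\big(\cos\psi,\,-\sin\psi,\,2\pi r,\,\pi r^2\sin\psi\big).
\]
By \eqref{first} and \eqref{kappa}, this is an analytic system for $\psi\in(0,\pi]$. So the cap is analytic up to its boundary, and $\mu$ is regular. The surface $\Sigma_\mu$ is not $C^2$, because $H$ jumps from $0$ to $\sqrt\lambda$ across the contact circle.
\end{proof}

\section{A monotonicity property of the profiles}\label{sec-mono}

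For $c>0$ we consider the system
\begin{equation}\label{ODE}
(\log q)'=\frac{2t(1-\rho)}N,\qquad D''=2q\rho,\qquad\rho=\Big(1+\frac DN\Big)^{-1/2},
\end{equation}
with $q(-1)=c$ and $D(-1)=D'(-1)=0$. By Lemma~\ref{lem-pole} it has a unique local solution, which is analytic in $(t,c)$. As long as the solution exists, $D$ is positive and strictly convex, and $0<\rho<1$. Hence $\log q$ stays locally bounded, and the solution extends to $[-1,1)$.

The function $b:=Nq$ satisfies $b'=-tD''$. Therefore
\[
b=D-tD',\qquad(\log b)'=-\frac{2t\rho}N,\qquad D''=\frac{2b\rho}N .
\]
Since $\rho/N\le C/\sqrt N$ in $[0,1)$, the functions $b$, $D$ and $D'$ have finite positive limits at $t=1$. If $t=-\cos\psi$, the pair $(D,D')$ solves
\[
\frac{dD}{d\psi}=D'\sin\psi,\qquad\frac{dD'}{d\psi}=\frac{2(D+D'\cos\psi)}{\sqrt{\sin^2\psi+D}},
\]
so $D$ and $D'$ are analytic in $(\psi,c)$ up to $\psi=\pi$. We define
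\begin{equation}\label{family}
\mu_c:=\frac{D''\,dt+b(1)\,\delta_1}{D(1)},\qquad\theta(c):=\frac{b(1)}{D(1)},\qquad\lambda(c):=\frac{\pi D(1)}{4\theta(c)} .
\end{equation}
Then $\mu_c\in\cM$. Its functions $a$ and $g$ are $b/D(1)$ and $D/D(1)$, and its function $\rho$ is the one in \eqref{ODE}.

Let $\mu$ be as in Proposition~\ref{prop-reg}, with $V(\mu)>v$. By \eqref{nopressure} and \eqref{logq}, the pair $\frac{4\lambda\theta}\pi(a/N,\,g)$ solves \eqref{ODE} for some $c>0$, with $D(1)=4\lambda\theta/\pi$. Hence:
\begin{equation}\label{ident}
\begin{split}
&\text{if $\mu$ minimizes $E_\lambda$ in $\cM_v$, with $\mu(\{1\})>0$ and $V(\mu)>v$,}\\
&\text{then $\mu=\mu_c$ for some $c>0$ such that $\lambda(c)=\lambda$.}
\end{split}
\end{equation}

In the rest of this section we use the notation
\[
\tau:=1+t,\qquad k:=\frac{D'}D,\qquad\beta:=\frac bD=1-tk,\qquad p:=\frac2\tau-k .
\]
The strict convexity of $D$ gives $k>1/\tau$, which is equivalent to each of the inequalities
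\begin{equation}\label{convex}
\beta<k\qquad\text{and}\qquad p<k .
\end{equation}
From \eqref{ODE} we also obtain
\begin{equation}\label{rules}
k'=\frac{2\rho\beta}N-k^2,\qquad\frac{\beta'}\beta=-\frac{2t\rho}N-k,\qquad\rho'=-\frac12\rho(1-\rho^2)\Big(k+\frac{2t}N\Big).
\end{equation}

\begin{prop}\label{prop-mono}
The functions $\theta(c)$ and $\lambda(c)$ have positive derivatives in $(0,+\infty)$.
\end{prop}

\begin{proof}
Let $w:=\partial_c\log D$. This function is analytic at $t=-1$, with $w(-1)=1/c$. We have $\partial_ck=w'$ and $\partial_c\rho=-\frac12\rho(1-\rho^2)w$. Differentiating the first identity in \eqref{rules} with respect to $c$, we get
\[
w''=-\frac{\beta\rho(1-\rho^2)}N\,w-\Big(\frac{2t\rho}N+2k\Big)w' .
\]
On the largest interval $(-1,t_1)\subset(-1,1)$ in which $w>0$, the function $\zeta:=-w'/(\beta w)$ therefore solves the Riccati equation
\begin{equation}\label{riccati}
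\zeta'=\frac{\rho(1-\rho^2)}N+\beta\zeta^2-k\zeta .
\end{equation}
As $t\to-1$ we have $\beta\sim2/\tau$, $\zeta=O(\tau)$ and $1-\rho=O(\tau)$. By \eqref{riccati}, the function $D\zeta$ is strictly increasing, and hence positive.

We claim that $1-\rho$ is an upper barrier for $\zeta$. Let $y:=1-\rho-\zeta$. Using \eqref{rules} and \eqref{riccati}, we compute
\[
y'=-\frac12\rho(1-\rho^2)\,p-\beta\zeta^2+k\zeta,
\]
which can be written as
\begin{equation}\label{barrier}
(Dy)'=\beta(1-\rho+\zeta)\,Dy+D(1-\rho)\Big(k-(1-\rho)\beta-\frac{\rho(1+\rho)}2\,p\Big).
\end{equation}
By \eqref{convex}, the last factor is larger than $k-(1-\rho)k-\rho k=0$. The coefficient of $Dy$ in \eqref{barrier} is positive and bounded near $-1$, and $Dy$ vanishes at $-1$. Hence $Dy$ is positive and strictly increasing.

In particular $0<\zeta<1$, and $-w'/w=\beta\zeta$ is bounded. So $t_1=1$ and $w(1)>0$. Since $D\zeta$ and $Dy$ are positive and increasing, and $\rho(1)=0$, we also have $0<\zeta(1)<1$. Finally, $\theta(c)=\beta(1)=1-k(1)$, and so
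\[
\frac d{dc}\log\theta(c)=\zeta(1)\,w(1)>0\qquad\text{and}\qquad\frac d{dc}\log\lambda(c)=\big(1-\zeta(1)\big)\,w(1)>0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem-small}
For every $c>0$ we have
\begin{equation}\label{bounds}
k<\frac2\tau,\qquad c-c^2\le\frac D{\tau^2}\le c,\qquad\cR(\mu_c)\le4\pi+\pi c .
\end{equation}
As $c\to0$, the measures $\mu_c$ converge weakly to $dt/2$, and
\begin{equation}\label{expansion}
\theta(c)\sim\frac c4,\qquad\qquad\lambda(c)=4\pi\Big(1+c\log\frac1c+O(c)\Big).
\end{equation}
\end{lemma}

\begin{proof}
Since $\beta=N/\tau^2+tp$, the first identity in \eqref{rules} gives
\[
(Dp)'=2(1-\rho)\frac D{\tau^2}-\frac{2\big(1-t(1-\rho)\big)}N\,Dp .
\]
The function $Dp$ vanishes at $-1$, and its derivative is positive wherever $Dp\le0$. Hence $p>0$. As $(D/\tau^2)'=-Dp/\tau^2$, it follows that $D\le c\tau^2$. Then $1-\rho\le\frac D{2N}\le\frac{c\tau}{2(1-t)}$, and so $(Dp)'\le c^2\tau/(1-t)$. Consequently
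\[
c-\frac D{\tau^2}\le c^2\int_{-1}^1\frac1{(1+t)^2}\int_{-1}^t\frac{1+s}{1-s}\,ds\,dt=c^2 .
\]
This proves the first two claims in \eqref{bounds}. It also shows that $g\to\tau^2/4$ as $c\to0$, and hence that $\mu_c\rightharpoonup dt/2$.

For $s>0$, let $\varrho_s:=(1+s\tau^2/N)^{-1/2}$. Then $\rho\ge\varrho_c$, and $\rho\le\varrho_{c-c^2}$ if $c<1$. In the variable $x:=(1-t)/(s\tau)$ we have
\[
\varrho_s=\sqrt{\frac x{1+x}},\qquad\tau=\frac2{1+sx},\qquad|dt|=\frac{2s\,dx}{(1+sx)^2}.
\]
Since $\Gamma$ is nonincreasing,
\[
\cR(\mu_c)-4\pi\le\frac\pi2\int_{-1}^1\Gamma(\varrho_c)\,dt\le\pi c\int_0^\infty\Big(\frac{1+2x}{\sqrt{x(1+x)}}-2\Big)\,dx=\pi c .
\]

To prove \eqref{expansion}, consider the function $(1+1/\rho)^2/q=(\sqrt N+\sqrt{N+D})^2/b$, which is a constant multiple of $H^2$. It equals $4/c$ at $t=-1$ and $1/\theta(c)$ at $t=1$. By \eqref{ODE} and \eqref{rules}, its logarithmic derivative is $(1-\rho)k$. Hence
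\begin{equation}\label{exact}
\theta(c)=\frac c4\,e^{-I}\qquad\text{and}\qquad\lambda(c)=\frac{\pi D(1)}c\,e^I,\qquad\text{where}\quad I:=\int_{-1}^1(1-\rho)\,k\,dt .
\end{equation}
By \eqref{bounds}, we have $D(1)=4c+O(c^2)$ and $\int_{-1}^1p\,dt=\log\frac{4c}{D(1)}=O(c)$. So we can replace $k$ by $2/\tau$ in $I$, with an error $O(c)$. Moreover, as $s\to0$,
\[
\int_{-1}^1(1-\varrho_s)\frac2\tau\,dt=2s\int_0^\infty\Big(1-\sqrt{\frac x{1+x}}\Big)\frac{dx}{1+sx}=s\log\frac1s+O(s).
\]
Taking $s=c$ and $s=c-c^2$, we find $I=c\log\frac1c+O(c)$. Now \eqref{expansion} follows from \eqref{exact}.
\end{proof}

\section{Classification of the minimizers, and proof of Theorems~\ref{thm-main}--\ref{thm-ineq}}\label{sec-proofs}

Proposition~\ref{prop-mono} and \eqref{expansion} show that
\begin{equation}\label{above}
\lambda(c)>4\pi\qquad\text{for all }c>0 .
\end{equation}
Now let $\lambda>4\pi$ and $v\in[0,v_*)$. By Lemma~\ref{lem-small} and \eqref{cont}, for small $c$ we have $\mu_c\in\cM_v$ and
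\[
E_\lambda(\mu_c)\le4\pi+\lambda+\pi c-\lambda\theta(c)<4\pi+\lambda .
\]
A measure with no atom at $1$ has energy at least $4\pi+\lambda$. Therefore:
\begin{equation}\label{binds}
\text{if $\lambda>4\pi$, then every minimizer $\mu$ of $E_\lambda$ in $\cM_v$ satisfies $\mu(\{1\})>0$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $\mu$ minimize $E_\lambda$ in $\cM=\cM_0$, as provided by Lemma~\ref{lem-ex}. If $\mu(\{1\})>0$, then $\mu$ is nondegenerate, so $V(\mu)>0$ and \eqref{ident} applies.

Suppose that $\lambda\le4\pi$. By \eqref{ident} and \eqref{above}, no minimizer of $E_\lambda$ has an atom at $1$, and so $\min E_\lambda=4\pi+\lambda$. By \eqref{lower}, round spheres minimize $J_\lambda$. If $\Phi$ is any minimizer, then $\mu_\Phi$ minimizes $E_\lambda$. Hence the contact set has zero area and $W[\Phi]=4\pi$. We conclude by Remark~\ref{rem-round}.

Suppose that $\lambda>4\pi$. By \eqref{binds} and \eqref{ident}, we have $\mu=\mu_c$ with $\lambda(c)=\lambda$. By Proposition~\ref{prop-mono} there is only one such $c$, so $\mu$ is the unique minimizer of $E_\lambda$. We set $\Sigma_\lambda:=\Sigma_\mu$. Proposition~\ref{prop-reg} shows that $\mu$ is regular, and gives $\bf 3^\circ$. By \eqref{attained} we have $J_\lambda[\Sigma_\lambda]=E_\lambda(\mu)$, so $\Sigma_\lambda$ minimizes $J_\lambda$, in view of \eqref{lower}.

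If $\Phi$ is any minimizer, then $\mu_\Phi=\mu$ and equality holds throughout \eqref{lower}. By Theorem~\ref{thm-sym}, either $\Phi$ or $-\Phi$ parametrizes a translate of $\Sigma_\lambda$. The translation is horizontal, because the contact set of $\Phi$ has area $\mu(\{1\})>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-area}]
The previous proof shows that $c\mapsto\lambda(c)$ maps $(0,+\infty)$ onto $(4\pi,+\infty)$, and that $\theta_{\lambda(c)}=\theta(c)$. By Proposition~\ref{prop-mono}, the map $\lambda\mapsto\theta_\lambda$ is analytic and has positive derivative. The first law in \eqref{laws} follows from \eqref{expansion}.

Let $\mu$ be the minimizer of $E_\lambda$. Since $\int(1+t)\,d\mu=1$,
\begin{equation}\label{deficit}
1-2\theta_\lambda=\int_{-1}^1\tau f\,dt>0,\qquad\text{where}\quad f=\frac{2a}{\sqrt{N\big(N+\frac4\pi\lambda\theta_\lambda\,g\big)}} .
\end{equation}
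Given $\theta<\frac12$, the boundary $\Sigma$ of a thin neighborhood of a disk, scaled to unit area and placed on the wall, has contact area larger than $\theta$. Then $\lambda(1-\theta_\lambda)\le W[\Sigma]+\lambda(1-\theta)$. It follows that $\theta_\lambda\to\frac12$ as $\lambda\to+\infty$.

By \eqref{deficit}, the measures $\mu$ then converge weakly to $\frac12(\delta_{-1}+\delta_1)$. So $v_\lambda\to0$ by \eqref{cont}, and $a\to\frac12$ and $g\to\frac\tau2$ pointwise in $(-1,1)$. By \eqref{convex} and \eqref{bounds} we have $a=\beta g\le2g/\tau$. As $g\le1$, this gives $\sqrt\lambda\,\tau f\le C/\sqrt N$ for large $\lambda$. By dominated convergence,
\[
\lim_{\lambda\to+\infty}\sqrt\lambda\,(1-2\theta_\lambda)=\int_{-1}^1\sqrt{\frac\pi{1-t}}\,dt=2\sqrt{2\pi},
\]
which is the second law in \eqref{laws}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-vol}]
Let $\mu$ be any minimizer of $E_\lambda$ in $\cM_v$. By \eqref{binds}, Proposition~\ref{prop-reg} applies to $\mu$. If we had $V(\mu)>v$, then \eqref{ident} and Proposition~\ref{prop-mono} would give $\Sigma_\mu=\Sigma_\lambda$, and hence $v_\lambda>v$, against our assumption. So $V(\mu)=v$, and $\Sigma_\mu$ is admissible, with $J_\lambda[\Sigma_\mu]=E_\lambda(\mu)$.

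If $\Phi\in\cA$ and $V[\Phi]=v$, then $\mu_\Phi\in\cM_v$ by \eqref{sym}. Hence \eqref{lower} shows that $\Sigma_\mu$ is a minimizer. If $\Phi$ is a minimizer too, then $\mu_\Phi$ minimizes $E_\lambda$ in $\cM_v$ and equality holds throughout \eqref{lower}. By Proposition~\ref{prop-reg} and Theorem~\ref{thm-sym}, either $\Phi$ or $-\Phi$ parametrizes a horizontal translate of $\Sigma_{\mu_\Phi}$, with $\nu$ as its outer normal. The second case would give $V[\Phi]<0$, so it does not occur.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-ineq}]
After a rotation we may assume that $e=-e_3$, so that $\theta=\mu_\Phi(\{1\})$. Since $\mu_\Phi$ has mean zero and is nondegenerate, $\theta<\frac12$. Let $\lambda>4\pi$ be such that $\theta_\lambda=\theta$. By \eqref{lower},
\[
W[\Phi]+\lambda(1-\theta)\ge E_\lambda(\mu_\Phi)\ge\min_\cM E_\lambda=W_*(\theta)+\lambda(1-\theta).
\]
If equality holds, then $\mu_\Phi$ is the minimizer of $E_\lambda$, and the last part of Theorem~\ref{thm-sym} applies.

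By $\bf 1^\circ$ of Theorem~\ref{thm-main} we have $J_{4\pi}[\Sigma_\lambda]>8\pi$, which is the inequality $W_*(\theta)>4\pi(1+\theta)$. By $\bf 2^\circ$, for each $\lambda>4\pi$ the function $\theta\mapsto W_*(\theta)-\lambda\theta$ has its only minimum point at $\theta_\lambda$. Since $\lambda\mapsto\theta_\lambda$ is a homeomorphism onto $(0,\frac12)$, the function $W_*$ is strictly convex and $W_*'(\theta_\lambda)=\lambda$. Finally, \eqref{laws} gives $W_*'(\theta)\sim2\pi(\frac12-\theta)^{-2}$ as $\theta\to\frac12$, and the last claim follows by integration.
\end{proof}

\begin{remark}\label{rem-genus}
{\rm A closed oriented $C^{1,1}$ surface of positive genus has $W\ge2\pi^2$, by the theorem of Marques and Neves \cite{MN} and smoothing. If it has unit area, its contact area is at most $\frac12$, and so $J_\lambda\ge2\pi^2+\frac\lambda2$. This exceeds $4\pi+\lambda$ when $\lambda<4\pi(\pi-2)$. In this range, which contains the threshold $4\pi$, the surfaces of Theorem~\ref{thm-main} are therefore the minimizers among closed connected oriented surfaces of any genus.}
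\end{remark}

\appendix

\section{The differential equation at the pole}

\begin{lemma}\label{lem-pole}
Let $q_0>0$, and let $\Psi$ be real analytic near $(q_0,1)$. Consider the system
\[
(\log q)'=\frac{2t(1-\rho)}N,\qquad D''=\Psi(q,\rho),\qquad\rho=\Big(1+\frac DN\Big)^{-1/2}.
\]
In a right neighborhood of $t=-1$ there is exactly one solution such that $q\to q_0$, $D\to0$ and $D'\to0$ as $t\to-1$. The functions $q$, $\rho$ and $D/(1+t)^2$ are analytic in $(t,q_0)$ at $t=-1$.
\end{lemma}

\begin{proof}
We use the variable $\tau=1+t$ and the unknown $G:=D/\tau^2$. For a solution we have $\rho\to1$, and hence $G\to G_0:=\frac12\Psi(q_0,1)$, as $\tau\to0$. Given $G$, define
\[
\rho_G(\tau):=\Big(1+\frac{\tau G(\tau)}{2-\tau}\Big)^{-1/2},\qquad
q_G(\tau):=q_0\exp\int_0^\tau\frac{2(s-1)}{2-s}\,\frac{1-\rho_G(s)}s\,ds .
\]
The problem is equivalent to the fixed point equation
\[
G(\tau)=\int_0^1(1-s)\,\Psi\big(q_G(s\tau),\rho_G(s\tau)\big)\,ds .
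\]
The quotient $(1-\rho_G(s))/s$ is an analytic function of $s$ and $G(s)$. Hence, for $|\tau|\le\delta$ and $\|G-G_0\|_\infty\le1$, the functions $\rho_G-1$ and $q_G-q_0$ are $O(\delta)$, and they depend on $G$ with Lipschitz constant $O(\delta)$ in the uniform norm. For small $\delta$, the right hand side is therefore a contraction of this ball in $C([0,\delta])$. It is also a contraction of the corresponding ball of bounded holomorphic functions of $(\tau,q_0)$ on a small polydisk. The two fixed points agree for real arguments, and the lemma follows.
\end{proof}

\end{document}
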